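\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Sublinear rigidity of polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a sublinear biLipschitz equivalence between polycyclic groups, read in Cornulier's Lie models, acts linearly on heights up to a sublinear error. As a consequence, two metabelian polycyclic groups are sublinearly biLipschitz equivalent exactly when their models are isomorphic.
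\end{abstract}

{\small {\bf Mathematics Subject Classification (2020).} 20F65, 20F69, 22E25.}

\section{Introduction}

The subject of this paper is the classification of polycyclic groups up to sublinear biLipschitz equivalence. We prove a rigidity theorem for all such equivalences, and we complete the classification for groups with abelian exponential radical.

Write $|x|$ for the distance to a base point. A map $\phi:X\to Y$ is a {\it sublinear biLipschitz equivalence} (SBE) if there are $\lambda\ge1$ and a nondecreasing function $\sigma(r)=o(r)$ such that
\[
\lambda^{-1}d(x_1,x_2)-\sigma(|x_1|+|x_2|)\le d(\phi x_1,\phi x_2)\le \lambda\, d(x_1,x_2)+\sigma(|x_1|+|x_2|)
\]
and $d(y,\phi X)\le\sigma(|y|)$ for all $x_1,x_2\in X$, $y\in Y$. These maps were introduced by Cornulier \cite{C2,C3}. They can be inverted up to sublinear error, and they induce biLipschitz homeomorphisms of asymptotic cones. Quasiisometries are the case of bounded $\sigma$.

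By a {\it model group} we mean a unimodular Lie group $G=E\rtimes Q$ of the following kind: $E\ne1$ is simply connected nilpotent with Lie algebra $\fe$, and $Q$ is a Carnot group that acts $\R$-diagonalizably on $\fe$, with no zero weight on $\fe/[\fe,\fe]$. The weights are homomorphisms $Q\to\R$. The quotient of $Q$ by their common kernel is a vector space $A$, and the projection $\pi:G\to A$ is the {\it height}. The data of a second model group carry primes.

Every polycyclic group is quasiisometric to a unimodular triangulable Lie group $S$, see \cite{C1}. Cornulier \cite{C2} showed that $S$, unless it is nilpotent, is SBE to an explicit model group. Here $E$ is the exponential radical of $S$, the group $Q$ is the Carnot group associated with $S/E$, and one keeps only the semisimple part of the action. For polycyclic groups of exponential growth, the classification problem (see \cite[Section 1]{Pa3}) is therefore to decide whether non-isomorphic model groups can be SBE.

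Our main result holds for all model groups.

\begin{theorem}\label{main1}
Let $\phi:G\to G'$ be an SBE between model groups. There is a linear isomorphism $L:A\to A'$, belonging to a finite set that depends only on $G$ and $G'$, such that
\[
|\pi'(\phi x)-L\pi(x)|=o(|x|).
\]
\end{theorem}

The weights of $\fe/[\fe,\fe]$ span finitely many open rays $\R_{>0}\nu_j$ in $A^*$. Let $\fn_j$ be the largest quotient of $\fe$ whose weights all lie on the $j$th ray. Then $a\in A$ acts on $\fn_j$ by $\exp(\nu_j(a)D_j)$, where $D_j$ is a derivation with positive eigenvalues. Thus the Heintze group $X_j=N_j\rtimes_{D_j}\R$ is a quotient of $G$.

\begin{theorem}\label{main2}
The map $L$ in Theorem \ref{main1} is induced by a graded isomorphism $Q\to Q'$. The rays can be numbered and normalized so that $\nu_j=\nu'_j\circ L$ for all $j$. Then $X_j$ and $X'_j$ are SBE, and $\tr D_j=\tr D'_j$.
\end{theorem}

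When the exponential radicals are abelian, these invariants are complete.

\begin{theorem}\label{main3}
Two model groups with abelian $E$ and $E'$ are SBE if and only if they are isomorphic.
\end{theorem}

Theorem \ref{main3} covers every metabelian polycyclic group of exponential growth, in particular those of the form $\Z^n\rtimes\Z^k$. For nonabelian $E$, Theorem \ref{main2} gives invariants but not a classification. We do not treat non-unimodular groups.

For nilpotent groups the SBE classification follows from the work of Pansu \cite{P}. It is also known for rank one symmetric spaces \cite{Pa1}, for Heintze groups with abelian nilradical \cite{Pa2}, and for products of these with symmetric spaces \cite{GP}. None of these classes contains a polycyclic group of exponential growth.

For quasiisometries, height rigidity was proved for Sol by Eskin, Fisher and Whyte \cite{EFW}, and for nondegenerate unimodular groups $\R^n\rtimes\R^k$ by Peng \cite{Pe}. The recent preprint \cite{O} proves it, with bounded error, for self-quasiisometries of every unimodular triangulable group. That proof starts from invariant measures on a compact space of quasiisometries. No such space is available for an SBE, whose additive error grows with the distance from the base point.

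We share three ingredients with these papers. The study of typical flats in large boxes comes from \cite{EFW,Pe}. The volume function $V$ of Subsection \ref{volume}, with its finite symmetry group, appears in \cite{O}, and so does a volume version of Lemma \ref{poly}. Our use of conditionally independent copies follows the entropy calculus of \cite{T} and the refinement method of \cite{TW}.

There are two new steps. First, the image of a random point of maximal entropy in a box again has maximal entropy in a box. This forces the height of the image to be affine along typical flats. Second, the affine map does not change when a small box is slid in a random way. This reaches the exponentially rare points that the first step cannot see.

Section \ref{prelim} describes the asymptotic cone and the entropy calculus. The two steps occupy Sections \ref{affine} and \ref{sliding}. The theorems are proved in Section \ref{proofs}, and Section \ref{examples} contains examples.

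\section{Preliminaries}\label{prelim}

We introduce a volume function on subsets of $A$ (Subsection \ref{volume}), coordinates on the asymptotic cone (Subsection \ref{cone}), and some rules for entropy (Subsection \ref{entropy}).

\subsection{The volume function}\label{volume}

Choose weight vectors $e_1,\dots,e_d$ that project to a basis of $\fe/[\fe,\fe]$. Their weights $\alpha_1,\dots,\alpha_d$ are nonzero and span $A^*$. A {\it monomial} is a nonzero iterated bracket $\mu$ of letters $e_{i_1},\dots,e_{i_l}$. Its weight is $\alpha_\mu=\alpha_{i_1}+\dots+\alpha_{i_l}$. For compact $\Omega\subset A$ put
\[
w_\mu(\Omega)=\max_\Omega\alpha_{i_1}+\dots+\max_\Omega\alpha_{i_l},\qquad
V(\Omega)=\max_{\mathcal B}\sum_{\mu\in\mathcal B}w_\mu(\Omega),
\]
where $\mathcal B$ runs over the bases of $\fe$ that consist of monomials. Each such basis contains all the $e_i$, and its weights add up to zero by unimodularity. So $V$ is the maximum of finitely many expressions
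\begin{equation}\label{Vform}
\sum_i n_i\max_\Omega\alpha_i,\qquad n_i\ge1,\quad \sum_i n_i\alpha_i=0 .
\end{equation}
Hence $V$ is continuous, homogeneous of degree one and translation invariant. It depends only on the numbers $\max_\Omega\alpha_i$, and it is strictly increasing in each of them.

By (\ref{Vform}), $\|v\|=V(\{0,v\})$ is a polyhedral norm. We give $A$ the Euclidean norm $|\cdot|$ defined by the John ellipsoid of its unit ball, and identify $A$ with $A^*$. We take the $\nu_j$ to be unit vectors and call them the {\it directions}. The polytope $P=\{a:\nu_j(a)\le1\text{ for all }j\}$ is compact and has one facet for each direction.

Call a linear isomorphism $L:A\to A'$ {\it admissible} if $V'(L\Omega)=V(\Omega)$ for all compact convex $\Omega$. Admissible maps are isometries of polyhedral norms, so they are orthogonal and finite in number. If $B$ is the Euclidean unit ball, then $a\in P$ if and only if $V(B\cup\{a\})=V(B)$. Therefore an admissible map sends $P$ to $P'$ and directions to directions.

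\subsection{Boxes and the asymptotic cone}\label{cone}

Fix a sequence $R_n\to\infty$ and a nonprincipal ultrafilter. All limits and all estimates $o(R_n)$ are taken along it. For a real sequence $t$ put $\val t=\lim R_n^{-1}\log|t_n|$. Let $\F$ and $\cO$ be the rings of sequences with $\val t<\infty$ and $\val t\le0$, and write $\rho^w=(e^{wR_n})$. Let $\bE=\exp(\fe\otimes\F)$.

Consider an $\cO$-module spanned by finitely many elements $\rho^we$, where the vectors $e$ span $\fe$. List these elements by decreasing $w$, and discard each one whose vector depends on the earlier vectors. This gives an {\it adapted basis} $(\rho^{w_i}f_i)$ of the module. Its {\it volume} is $\vol=\sum w_i$. If such a module $\fk$ is a Lie algebra, we call $K=\exp\fk$ a {\it box group}. The structure constants of an adapted basis of $\fk$ are bounded in $n$.

The main example is $K(\Omega)$, whose Lie algebra $\fk(\Omega)$ is generated by the elements $\rho^{\max_\Omega\alpha_i}e_i$. It is spanned by the $\rho^{w_\mu(\Omega)}\mu$, so $\vol K(\Omega)=V(\Omega)$. We write $K_a=K(\{a\})$. The union of all the $K(\Omega)$ is $\bE$.

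In a free nilpotent Lie group there is a product of one-parameter subgroups of the generators which, as a function of the parameters, has a polynomial right inverse. To see this, match one term of the lower central series at a time with iterated commutators. We obtain the following fact.

\begin{itemize}
\item[(F)] If $Y_1,\dots,Y_p$ generate $\fk$ as a Lie algebra over $\cO$, then some word
\[
\Phi(t)=\exp(t_1Y_{i_1})\cdots\exp(t_NY_{i_N})
\]
maps $\cO^N$ onto $K$ and has a polynomial right inverse. At some $t\in\R^N$ its differential, in exponential coordinates, maps $\cO^N$ onto $\fk$.
\end{itemize}

Let $\bG$ be the asymptotic cone of $G$ at the identity. For $g\in\bE$ and $q\in Q$, let $[g,q]\in\bG$ be the class of $(g_n\delta_{R_n}q)$, where $\delta$ denotes the dilations of $Q$. Every point has this form. Its height is $\pi(q)$. Give $Q$ a Carnot metric. Then $[g,q]\mapsto q$ is Lipschitz, and $q\mapsto[g,q]$ is a biLipschitz embedding, whose image is the {\it flat} of $g$. There is a constant $C$ such that for all $r\ge0$:
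\begin{itemize}
\item[(C1)] if $d([g,q],[g^*,q^*])\le r$, then $g^*\in gK(B(\pi q,Cr))$;
\item[(C2)] if $g^*\in gK(B(\pi q,r))$, then $d([g,q],[g^*,q])\le Cr$.
\end{itemize}
For (C1), a geodesic expresses $g_n^{-1}g_n^*$ as a product of $O(R_n)$ elements whose coordinates in an adapted basis of $\fk(B(\pi q,Cr))$ are at most $e^{o(R_n)}$. By the Baker--Campbell--Hausdorff formula the same holds for the product. For (C2), translate to $g=1$, $q=1$ and use (F). Since $\alpha_i\ne0$, the element $\exp(te_i)$ has length $O(1+\log^+|t|)$ in $G$.

A coset $gK(\Omega)$ is a {\it box over} $\Omega$. The point $[g^*,q]$ {\it lies in} this box if $\pi(q)\in\Omega$ and $g^*\in gK(\Omega)$. Applying (C1) along arbitrarily fine chains gives:
\begin{itemize}
\item[(C3)] a connected subset of $\bG$ with heights in $\Omega$ lies in one box over $\Omega$.
\end{itemize}

\subsection{Entropy}\label{entropy}

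A {\it random element} of $\bE$ is a sequence $g=(g_n)$ of $E$-valued random variables such that every sequence of outcomes belongs to $\bE$. Random elements of $\cO^N$ and random points of $\bG$ are defined in the same way. A relation such as $g^*\in gK$ is always required for every sequence of outcomes, after null sets have been discarded. The errors $o(R_n)$ implicit in it are then uniform.

Let $h(g)=\lim h(g_n)/R_n\in[-\infty,\infty)$, where $h(g_n)$ is the differential entropy with respect to Haar measure. Conditional entropy and mutual information $I$ are normalized likewise. A random element of a box group $K$ has entropy at most $\vol K$. A {\it noise} for $K$ is a random $k\in K$ with $h(k)=\vol K$, independent of everything introduced before. For instance, one can take adapted coordinates uniform in $[0,1]$. Put $h(gK)=h(gk)$.

\begin{itemize}
\item[(E1)] Every random $g^*\in gK$ satisfies $h(g^*)\le h(gK)$.
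\end{itemize}
Indeed, $h(g^*)=h(g^*|gk)+I(g^*;gk)\le\vol K+I(g;gk)=h(gk)$. So $h(gK)$ is the largest entropy of a representative of the random coset $gK$. We call $g$ {\it $K$-generic} if $h(g)=h(gK)$. It is then generic for every smaller box group.

\begin{itemize}
\item[(E2)] $g$ is $K$-generic if and only if there is a random $z$ with $g\in zK$ and $h(g|z)=\vol K$.
\end{itemize}
If $g$ is generic, take $z=gk$. Conversely, $h(gK)=h(zk)\le I(g;z)+\vol K=h(g)$. By {\it fixing $z$} we mean conditioning on values of $z_n$ for which the entropy of $g_n$ is at least its average. Then $g$ lies in a nonrandom coset and has entropy $\vol K$, so it is still generic.

\begin{itemize}
\item[(E3)] If $K\subset K_1$, then $h(gK_1)-\vol K_1\le h(gK)-\vol K$.
\end{itemize}
This is the inequality $I(g;gkk_1)\le I(g;gk)$ for noises $k,k_1$.

\begin{lemma}\label{poly}
Let $\Phi:\cO^N\to\bE$ be polynomial. Suppose that at some $t^0\in\R^N$ the image of $\cO^N$ under $d\Phi$ contains a module of volume $w$. If $t\in\cO^N$ is random and $h(t|z)=0$ for a random variable $z$, then $h(\Phi(t)|z)\ge w$.
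\end{lemma}

\begin{proof}
Some maximal minor $\Delta$ of $d\Phi$ has $\val\Delta(t^0)\ge w$. Both $t_n$ and $t^0$ lie in a cube $[-T_n,T_n]^N$ with $\log T_n=o(R_n)$. By the Remez inequality \cite{BG}, a polynomial of degree at most $D$ is smaller than $\epsilon$ times its maximum modulus on a proportion $O(\epsilon^{1/D})$ of a cube. So for some $c>0$ the mean of $|\Delta_n(t^0)/\Delta_n|^c$ over the cube is bounded. Gibbs' inequality gives
\[
c\,\mathbb E\log|\Delta_n(t^0)/\Delta_n(t_n)|\le O(1)+N\log(2T_n)-h(t_n|z_n)=o(R_n).
\]
The map that records $\Phi$ and the variables not differentiated in $\Delta$ has Jacobian $\pm\Delta$. By B\'ezout's theorem it has bounded multiplicity where $\Delta\neq0$. Hence
\[
h(\Phi_n(t_n)|z_n)\ge h(t_n|z_n)+\mathbb E\log|\Delta_n(t_n)|-o(R_n).\qedhere
\]
\end{proof}

\begin{itemize}
\item[(E4)] If $g$ lies in a nonrandom coset of $K_1$, then $h(gK_2)\le\vol(\fk_1+\fk_2)$. If $g\in zK_1$ and $h(g|z)=\vol K_1$, then $h(gk_2|z)\ge\vol(\fk_1+\fk_2)$ for a noise $k_2$ of $K_2$.
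\end{itemize}
Any two flags in $\fe$ have a common basis, so $K_1\cap K_2$ is a box group of volume $\vol K_1+\vol K_2-\vol(\fk_1+\fk_2)$. The first claim is then (E3) for $K_1\cap K_2\subset K_2$. The second is Lemma \ref{poly} for the product map at the origin.

We say that $g$ is {\it generic along} $Y$ if $h(g\exp(tY))=h(g)>-\infty$ for an independent $t$, uniform in $[0,1]$. A $K$-generic element is generic along every $Y\in\fk$. Here is a converse.

\begin{lemma}\label{walk}
Let $g$ be generic along generators $Y_1,\dots,Y_p$ of $\fk$. Then there are $g=g_0,g_1,\dots,g_N$, all with the law of $g$, such that $g_l\in g_{l-1}\exp(\cO Y_{i_l})$ and $h(g_N|g_0)=\vol K$. In particular $g$ is $K$-generic.
\end{lemma}

\begin{proof}
Use the word $\Phi$ from (F). Given $g_{l-1}$, choose a new uniform $t_l$ and put $z_l=g_{l-1}\exp(t_lY_{i_l})$. Let $(g_l,t_l^*)$ be a conditionally independent copy of $(g_{l-1},t_l)$ given $z_l$. The entropy of $t_l^*$, given all the variables chosen before it, is
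\[
h(t_l|z_l)=-I(t_l;z_l)=h(g)-h(z_l)=0.
\]
So $\tau=(t_l-t_l^*)_l$ has $h(\tau|g_0)=0$. Since $g_N=g_0\Phi(\tau)$, Lemma \ref{poly} and (E2) apply.
\end{proof}

Finally, partition $G$ into the Voronoi cells of a net. For a random point $x$, let $H(x)$ be the limit of $R_n^{-1}$ times the Shannon entropy of the cell of $x_n$.
\begin{itemize}
\item[(E5)] An SBE preserves $H$. If $x=[g,q]$ has height in $\Omega$, then $H(x)\le h(gK(\Omega))$. If it has constant height $a$, then $H(x)=h(gK_a)$.
\end{itemize}
For the first claim, we may take the SBE constant on cells. It is at most $e^{o(R_n)}$-to-one on the cells involved. Next, the entropy of the cell of $x_n=g_nq_n$ differs by $O(1)$ from the differential entropy of
\[
x_n\xi_E\xi_Q=(g_n\cdot q_n\xi_Eq_n^{-1})(q_n\xi_Q),
\]
where $\xi_E,\xi_Q$ are uniform in unit balls of $E$ and $Q$. The second factor contributes $O(\log R_n)$, because $Q$ has polynomial growth. This gives the inequality, and the equality for nonrandom $q_n$. If $q_n$ is random of height $a$, then by (C1) the cell of $x_n$ still determines $gK_a$, so the equality persists.

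\section{Generic implies affine}\label{affine}

We now show that the height of the image is affine along a generic flat of a box. Fix an SBE $\phi:G\to G'$, and use the same letter for the induced map $\bG\to\bG'$. Fix also a continuous section $s:A\to Q$ of $\pi$, and abbreviate $[g,s(a)]$ to $[g,a]$.

A random $g$ {\it has profile} $u:\Omega\to A'$ if $\pi'\phi[g,a]=u(a)$ for all $a\in\Omega$ and all sequences of outcomes. Thus $u$ is nonrandom and continuous.

\begin{lemma}\label{condition}
Suppose we are given finitely many random elements, compact subsets of $A$ and bounded random real quantities. Suppose also that finitely many statements hold, each of the form ``$g$ is $K$-generic'' or ``$g\in zK$ and $h(g|z)=\vol K$''. After conditioning on suitable events, the elements have profiles on the given sets, the quantities are nonrandom, and the statements still hold.
\end{lemma}

\begin{proof}
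Record the heights of the images, rounded to a lattice in $A'$, at $o(R_n/\log R_n)$ points that become dense in the given sets. Record the real quantities to precision $1/R_n$. This defines a partition with $e^{o(R_n)}$ atoms.

Each statement says that a defect, either $h(g_nk_n)-h(g_n)$ or $R_n\vol K-h(g_n|z_n)$, is $o(R_n)$. Conditioning on the partition raises the average defect by at most $o(R_n)$. On every atom the defect is at least $-o(R_n)$. Choose an atom that minimizes the sum of the defects.
\end{proof}

The word ``conditioning'' below refers to this lemma. Relations that hold for all outcomes are unaffected by it.

\begin{lemma}\label{saturate}
Let $W\subset A$ be a convex body, and let $g$ be $K(W)$-generic with profile $u$ on $W$. For $a\in W$, write $\phi[g,a]=[g'_a,q'_a]$ with $g'_a$ generic for $K'_{u(a)}$. Then $h(g'_a)=h(g)$, the element $g'_a$ is $K'(uW)$-generic, and
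\[
V'(uW)=V(W).
\]
\end{lemma}

\begin{proof}
The equality $h(g'_a)=h(g)$ is (E5). Fix a convex body $W_0$ in the interior of $W$, and a small $\eta>0$. Let $a\in W_0$ and $g^*\in g'_aK'(B(u(a),\eta))$. By (C2) the point $\phi^{-1}[g^*,q'_a]$ is within $O(\eta)$ of $[g,a]$. By (C1) it lies in the box $gK(W)$. So (E5) gives
\[
h(g^*)\le H([g^*,q'_a])\le h(gK(W))=h(g'_a).
\]
Thus $g'_a$ is $K'(B(u(a),\eta))$-generic.

Choose $a_0,\dots,a_p\in W_0$ so that the balls $B_l=B(u(a_l),\eta)$ cover $uW_0$ and $g'_{a_{l+1}}\in g'_{a_l}K'(B_l)$. Suppose $g'_{a_l}$ is generic for $K'(B_0\cup\dots\cup B_l)$. Then so is $g'_{a_{l+1}}$, because it has the same coset and the same entropy. By Lemma \ref{walk} it is generic for $K'(B_0\cup\dots\cup B_{l+1})$. By induction $g'_{a_p}$ is $K'(uW_0)$-generic.

By (C3), all the $g'_a$ with $a\in W$ lie in the same coset of $K'(uW)$. By (E3),
\[
h(g'_aK'(uW))\le h(g)+V'(uW)-V'(uW_0).
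\]
Letting $W_0$ exhaust $W$, we see that $g'_a$ is $K'(uW)$-generic.

By fixing $z$ in (E2) we may assume $h(g)=V(W)$. Then
\[
V'(uW)\le h(g'_aK'(uW))=V(W).
\]
For the reverse inequality, apply Lemma \ref{walk} to $g$ and the generators $\rho^{\max_W\alpha_i}e_i$. Each $g_l$ has profile $u$, and consecutive flats share a point over $W$. By (C3), the images of all these flats over $W$ lie in one box over $uW$, which is determined by $g_0$. After fixing $g_0$ we get $V(W)\le H([g_N,a])\le V'(uW)$.
\end{proof}

\begin{proposition}\label{isaffine}
In Lemma \ref{saturate}, $u$ is affine and its linear part is admissible.
\end{proposition}

\begin{proof}
The lemma applies to all convex bodies in $W$. By continuity, $V'(u\Omega)=V(\Omega)$ for all compact convex $\Omega\subset W$. Taking segments shows that $u$ is Lipschitz. Rescaling at a point of differentiability gives $V'(Du\,\Omega)=V(\Omega)$ for all compact convex $\Omega\subset A$. In particular $Du$ is injective, so $\dim A\le\dim A'$. The same argument for $\phi^{-1}$ gives equality. Hence $Du$ is admissible wherever it exists, and $u$ is $1$-Lipschitz for the Euclidean norms.

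Let $B(a,r)\subset W$. Its image lies in $B(u(a),r)$, and these two sets have the same value of $V'$. By strict monotonicity, each $f_j=\nu'_j\circ u$ takes the value $f_j(a)+r$ at some point $b$ with $|b-a|=r$. Therefore, for $|v|\le r$,
\[
f_j(a+v)+f_j(a-v)-2f_j(a)\ge 2r-|b-a-v|-|b-a+v|\ge-|v|^2/r .
\]
By (\ref{Vform}), some combination of all the $f_j$ with positive coefficients vanishes. So the second differences are also bounded above by $O(|v|^2/r)$, and $u$ is $C^1$ in the interior of $W$. Since $Du$ takes finitely many values, it is constant.
\end{proof}

From now on we regard such a profile as an affine map defined on all of $A$. Call a convex body {\it regular} if each $\nu_j$ attains its maximum at a point with a unique supporting hyperplane.

\begin{lemma}\label{unique}
Let $W$ be regular. Let $g$ and $g^*\in gK(W)$ be $K(W)$-generic, with profiles $u$ and $u^*$ on $W$. Then $u=u^*$. After conditioning, the points $\phi[g,a]$ and $\phi[g^*,a]$, $a\in W$, all lie in the same box over $uW$.
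\end{lemma}

\begin{proof}
Suppose first that $g^*\in gK_a$, where $a\in\partial W$ has a unique supporting hyperplane. Then $u(a)=u^*(a)$. Let $W_1\subset W$ be a convex body containing $a$, and put $z=gk$ with $k$ a noise for $K(W_1)$. We have $h(g^*)=h(g)$ and $I(g^*;z)\le I(g;z)$, so $h(g|z)=h(g^*|z)=V(W_1)$. As this is the largest possible value, we can fix $z$ so that both $g$ and $g^*$ have entropy $V(W_1)$.

By Lemmas \ref{saturate} and \ref{walk}, a representative of the common point $\phi[g,a]$ is generic for $K'(uW_1\cup u^*W_1)$ and has entropy $V(W_1)$. Hence
\[
V'(uW_1\cup u^*W_1)\le V(W_1)=V'(uW_1)=V'(u^*W_1).
\]
So each $\nu'_j$ has the same maximum on $uW_1$ and on $u^*W_1$. Let $W_1$ shrink to a segment issuing from $a$. The linear parts then satisfy $\nu'_j(Lv)^+=\nu'_j(L^*v)^+$ for all $v$ in an open half-space. Thus $\nu'_j\circ L=\nu'_j\circ L^*$ for all $j$, with at most one exception. By (\ref{Vform}) the remaining directions span, so $u=u^*$.

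In general, let $k$ be a noise for $K(W)$ and write $gk=g^*k^*$. Then $h(k^*|g^*)=V(W)$, so $I(k^*;g^*)=0$. By (F), we can factor $k$ and $k^*$ into elements of groups $K_a$, with $a$ as above. Multiplying $g$ by a partial product of $k$ does not lower its entropy, and the same holds for $g^*$ and $k^*$. We obtain a chain of $K(W)$-generic elements from $g$ to $g^*$ in which consecutive flats share a point. Condition so that all of them have profiles, and apply the first case and (C3).
\end{proof}

\section{Sliding boxes}\label{sliding}

By Lemmas \ref{condition} and \ref{unique}, each nonrandom box over a ball has a well-defined affine {\it profile}, that of its generic elements. We now compare the profiles of different boxes.

\begin{proposition}\label{grow}
There is $c=c(G)>0$ with the following property. If $\Omega\subset\Omega^+$ are balls with radii $r_0\le r_1\le(1+c)r_0$ and $g_*\in\bE$, then $g_*K(\Omega)$ and $g_*K(\Omega^+)$ have the same profile. If its linear part sends $\nu_j$ to $\nu'_j$, then $\tr D_j=\tr D'_j$.
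\end{proposition}

The smaller box is an exponentially small part of the larger one, so Lemma \ref{unique} does not apply directly. We pass from one to the other through boxes over small polytopes. Put $p_j=\tr D_j$.

\subsection{Windows}

Fix constants $0<\eta\ll r\ll r_0$. The constant $\eta$ is chosen last, depending on $r$, $\Omega^+$, the section $s$ and the Lipschitz constant of $\phi$. A {\it window} with centre $b\in\Omega^+$ is a polytope
\[
W=\{a:\nu_j(a)\le c_j\text{ for all }j\},\qquad |c_j-\nu_j(b)-r|\le\eta,\quad c_j\le\max_{\Omega^+}\nu_j .
\]
It is regular, it is within $O(\eta)$ of $b+rP$, and $\max_W\nu_j=c_j$.

Let $\xi$ be a fixed point in the relative interior of the $j$th facet of $P$. If $\eta$ is small and a compact set $\gamma$ is close enough to $b+r\xi$, then
\begin{equation}\label{gain}
\vol\big(\fk(W)+\fk(\gamma)\big)=V(W)+p_j\big(\max_\gamma\nu_j-c_j\big)^+ .
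\end{equation}
To see this, work in one weight space $\fe_\alpha$. All the exponents $w_\mu(\gamma)$ are close to $\alpha(b+r\xi)$. So is $w_\mu(W)$ when all the letters of $\mu$ have direction $\nu_j$. For the other monomials, $w_\mu(W)$ is larger by a definite multiple of $r$. These other monomials span the kernel of $\fe_\alpha\to\fn_j$, and they contribute equally to the two adapted bases. The remaining exponents change from $|\alpha|c_j$ to $|\alpha|\max(c_j,\max_\gamma\nu_j)$. Summing over $\alpha$ gives (\ref{gain}). The same formula holds in $G'$.

Call a monomial {\it mixed} if its letters do not all have the same direction. Let $|\mu|$ be the sum of $|\alpha_i|$ over the letters of $\mu$. By strict convexity there is $\theta>0$ with $|\alpha_\mu|\le|\mu|-2\theta$ for all mixed $\mu$. Let $\fm$ be the $\cO$-span of the elements
\[
\rho^{\,w_\mu(\Omega^+)-\theta r_1}\mu,\qquad\mu\text{ mixed}.
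\]
It is an ideal of $\fk(\Omega^+)$. For mixed $\mu$ and every window $W$,
\[
w_\mu(\Omega)\ge w_\mu(\Omega^+)-2cr_0|\mu|,\qquad
w_\mu(W)\le w_\mu(\Omega^+)-2\theta r_1+O(r).
\]
So for small $c$ and $r$ we have $\fm\subset\fk(\Omega)$, and $\fm$ contains $\rho^{w_\mu(W)}\mu$ for all mixed $\mu$ and all windows $W$. Let $J(W)$ be the box group with Lie algebra $\fj(W)=\fm+\fk(W)$.

\begin{lemma}\label{slide}
Let $W$ be a window, and let $W^+$ be a window with the same centre, obtained by raising one constant $c_j$ by $\epsilon>0$. Let $g$ be $J(W)$-generic with profile $u$ on $W$. Number the directions so that the linear part of $u$ sends each $\nu_i$ to $\nu'_i$. Then $p_j\le p'_j$.

Suppose that $p_j=p'_j$, and that $g^+\in gK(W^+)$ is $K(W^+)$-generic with profile $u^+$ on $W^+$. Then $u^+=u$.
\end{lemma}

\begin{proof}
Choose, before $\eta$, a point $\xi$ in the relative interior of the $j$th facet of $P$ that is fixed by no nontrivial admissible map $A\to A$. Let $a$ be a point of the $j$th facet of $W$ within $\eta$ of $b+r\xi$. For $0\le t\le\epsilon$, put $a_t=a+t\nu_j$, and let $W_t$ be the window with $c_j$ replaced by $c_j+t$.

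Let $z=gk$, with $k$ a noise for $K(W)$. Then $z$ is $J(W)$-generic and $h(g|z)=V(W)$. Condition so that $g$ has a profile $\tilde u$ on $W^+$, which extends $u|_W$. By Lemma \ref{unique} we may also assume that $z$ has profile $u$ on $W$, and that $\phi[g,a]$ and $\phi[z,a]$ lie in the same box over $uW$. Put
\[
f(t)=\nu'_j\big(\tilde u(a_t)-u(a)\big).
\]

{\it A lower bound for $f$.} For this step only, fix $z$. By (E4), (E5) and (\ref{gain}),
\[
H([g,a_\epsilon])\ge V(W)+p_j\epsilon .
\]
Let $\gamma=\{\tilde u(a_t):0\le t\le\epsilon\}$, a set close to $u(a)$. By (C3), the point $\phi[g,a_\epsilon]$ is represented by an element of a fixed translate of $K'(uW)K'(\gamma)$. By (E4) and (\ref{gain}), its entropy is at most $V(W)+p'_j\max f$. Hence
\begin{equation}\label{lower}
p_j\epsilon\le p'_j\max_{[0,\epsilon]}f .
\end{equation}

{\it The two image points are far apart.} Let $e'_i$ be a generator of $\fe'$ whose weight $\beta$ has direction other than $\nu'_j$. Let $\chi:\bE'\to\F$ be the homomorphism given by the $e'_i$-coordinate modulo commutators. The number $M=\max_{uW}\beta$ exceeds $\beta(u(a))$ by a definite multiple of $r$. Let $g',z'$ represent $\phi[g,a]$ and $\phi[z,a]$. After conditioning,
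\[
M_0=\max\{\val\chi(z'^{-1}g'),\ \beta(u(a))\}
\]
is nonrandom, and $M_0\le M$. If we fix $z$, then $g'K'_{u(a)}$ lies in a fixed translate of $\{k'\in K'(uW):\val\chi(k')\le M_0\}$. Since $\chi$ is a coordinate for an adapted basis of $\fk'(uW)$,
\[
V(W)\le H(\phi[g,a])\le V'(uW)-(M-M_0).
\]
So $M_0=M$.

Now move from $a$ to $a_t$. By (C1), and since $\eta$ is small, both representatives change by elements on which $\val\chi<M$. Thus representatives $g'_t,z'_t$ of $\phi[g,a_t]$ and $\phi[z,a_t]$ satisfy
\begin{equation}\label{apart}
\val\chi(z_t'^{-1}g'_t)=M .
\end{equation}

{\it An upper bound for $f$.} Fix $t$, and let $k_1,k_2$ be noises for $K_{a_t}$. Since the mixed monomials are absorbed by $\fm$,
\[
\fj(W)+\fk_{a_t}=\fj(W_t).
\]
By (E2) and (E4), $gk_1$ and $zk_2$ are therefore $J(W_t)$-generic. In particular they are generic elements of the same coset of $K(W_t)$. By Lemma \ref{unique}, after conditioning they have a common profile $u_t$, and their images lie in one box over $u_tW_t$. Their flats pass through $[g,a_t]$ and $[z,a_t]$. So $u_t(a_t)=\tilde u(a_t)$, and (\ref{apart}) gives
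\[
\max_{u_tW_t}\nu'_i\ \ge\ \max_{uW}\nu'_i=\max_{uW_t}\nu'_i\qquad(i\ne j).
\]
On the other hand $V'(u_tW_t)=V(W_t)=V'(uW_t)$. By strict monotonicity,
\[
\max_{u_tW_t}\nu'_j\le\max_{uW_t}\nu'_j=\nu'_j(u(a))+t,
\]
and equality implies $u_tW_t=uW_t$. In particular $f(t)\le t$. With (\ref{lower}), this gives $p_j\le p'_j$.

{\it The case $p_j=p'_j$.} Now (\ref{lower}) forces $f(\epsilon)=\epsilon$, so $u_\epsilon W^+=uW^+$. By Lemma \ref{unique}, $u_\epsilon=u^+$. Thus $u^{-1}u^+$ is an isometry of $W^+$ with admissible linear part $S$. As $S$ preserves $P$, this isometry moves $b$ by $O(\eta)$. It moves $a_\epsilon$ by $|\tilde u(a_\epsilon)-u(a_\epsilon)|$, which tends to $0$ with $\eta$. Hence $S\xi$ is close to $\xi$, and $S$ is the identity. A translation that preserves $W^+$ is trivial, so $u^+=u$.
\end{proof}

\subsection{Proof of Proposition \ref{grow}}

Let $g_0$ be a generic element of $g_*K(\Omega)$ with profile $u$. Let $b_0$ be the centre of $\Omega$, and put $W_0=b_0+rP$. Since $J(W_0)\subset K(\Omega)$, Lemma \ref{slide} applies to $g_0$ and $W_0$ in every direction. It gives $p_j\le p'_j$ for all $j$. The same argument for $\phi^{-1}$ gives $\sum p'_j\le\sum p_j$. So $p_j=p'_j$ for all $j$.

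Let $o$ be the centre of $\Omega^+$. Move a centre $b$ in $B(o,r_1-r)$, starting from $b_0$, by steps of length at most $\eta$. To pass from $b+rP$ to the next window $b^*+rP$, first raise the $c_j$ one at a time to $\max(\nu_j(b),\nu_j(b^*))+r$. We get windows $W_0,\dots,W_N$. Each of them is contained in the previous one, or is obtained from it as in Lemma \ref{slide}.

When $b=o+(r_1-r)\nu_j$, the algebra $\fk(b+rP)$ contains the generators of $\fk(\Omega^+)$ of direction $\nu_j$. We let the centre visit these points in the order given by the word (F) for $K(\Omega^+)$.

Take independent noises $k_l$ for $K(W_l)$, and put $g_l=g_0k_1\cdots k_l$. The word (F) is obtained from the product $k_1\cdots k_N$ by setting some coordinates equal to zero. By Lemma \ref{poly}, $h(g_N)\ge V(\Omega^+)$. So $g_N$ is a generic element of $g_*K(\Omega^+)$.

We claim that $g_l$ is $J(W_l)$-generic. It is $K(W_l)$-generic by construction. Put $x=k_1\cdots k_l\in K(\Omega^+)$ and let $Y\in\fm$. Then $\operatorname{Ad}_xY\in\fm\subset\fk(\Omega)$. For an independent uniform $t$,
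\begin{align*}
h(g_l\exp(tY))-h(g_l)&=I(t;g_l\exp(tY))\le I(t;g_l\exp(tY)\,|\,x)\\
&=h\big(g_0\exp(t\operatorname{Ad}_xY)\,\big|\,x\big)-h(g_0)\le V(\Omega)-V(\Omega)=0 .
\end{align*}
So $g_l$ is generic along $Y$, and the claim follows from Lemma \ref{walk}.

Condition so that all the $g_l$ have profiles, keeping these genericity statements. By Lemmas \ref{unique} and \ref{slide} and induction, the profile of $g_l$ on $W_l$ is $u$. The profile of $g_N$ on $\Omega^+$ is affine and agrees with $u$ on an open set. So it equals $u$. \qed

\section{SBEs between model groups}\label{proofs}

We are ready to prove the three theorems.

\begin{proof}[Proof of Theorem \ref{main1}]
Any two nested balls are joined by a finite chain of balls as in Proposition \ref{grow}. Any two boxes over balls are contained in a third. So all boxes over balls have the same profile $u$. By (C2), a generic flat of $gK(B(a,r))$ passes within $Cr$ of $[g,a]$. Letting $r\to0$, we get $\pi'\phi[g,a]=u(a)$ for all $g\in\bE$ and $a\in A$.

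This holds for every continuous section $s$. Given $q\in Q$, we can change $s$ near $\pi(q)$ so that $s(\pi q)=q$, and this does not change the affine map $u$. Since $\phi$ preserves the base point of the cone, $u$ is linear. Thus
\begin{equation}\label{conestatement}
\pi'\circ\phi=L\circ\pi\quad\text{on }\bG
\end{equation}
for some admissible $L$.

The sequence $R_n$ was arbitrary. So there are admissible maps $L_R$ such that
\[
\sup_{|x|\le R}|\pi'(\phi x)-L_R\pi(x)|=o(R)\qquad(R\to\infty).
\]
There are only finitely many admissible maps. Hence $L_R=L_{R'}$ for large $R$ and $R\le R'\le2R$, and $L_R$ is eventually constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $F(q)$ be the $Q'$-coordinate of $\phi[1,q]$. The map $F:Q\to Q'$ is Lipschitz, and $\pi'F=L\pi$. The fibres of $\pi$ in $Q$ are connected. By (\ref{conestatement}) and (C3), $\phi$ maps each of them into a single flat. So $F$ is uniformly biLipschitz on these fibres.

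By Pansu's theorem \cite{P}, a Lipschitz map between Carnot groups is almost everywhere differentiable, with a graded homomorphism as differential. Such a differential of $F$ covers $L$ and is injective on $\ker\pi$, so it is injective. By symmetry $\dim Q=\dim Q'$, so it is an isomorphism.

The map $L$ matches the directions because it is admissible. The traces agree by Proposition \ref{grow}. It remains to compare $X_j$ with $X'_j$.

Let $\psi:G\to X_j$ and $\psi':G'\to X'_j$ be the quotient maps. Properties (C1) and (C2) do not use unimodularity, so they hold for $X_j$. Every $\nu_i$ with $i\neq j$ is unbounded above on the half-space $\{\nu_j\le t\}$. It follows that $[g,q]$ and $[g^*,q^*]$ have the same image in the cone of $X_j$ if and only if they have the same value $t$ of $\nu_j\circ\pi$ and $g^{-1}g^*\in K(\Omega)$ for some compact $\Omega\subset\{\nu_j\le t\}$. By (F) and (C3), the last condition says that the two points are joined by a path on which $\nu_j\circ\pi\le t$.

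By (\ref{conestatement}), both $\phi$ and $\phi^{-1}$ preserve this relation. So $\phi$ descends to a bijection between the cones of $X_j$ and $X'_j$. The maps $\psi$ and $\psi'$ are Lipschitz, and paths lift through them with comparable length. Hence this bijection is biLipschitz, with constants independent of the cone. On every cone it is induced by $\psi'\circ\phi\circ\iota$, where $\iota$ is a section of $\psi$ with $|\iota x|\le C|x|$. If this map were not an SBE, a sequence of points violating the definition would give a contradiction in some cone (see also \cite{C2}).
\end{proof}

For the last theorem we use the following result.

\begin{theorem}[Pallier \cite{Pa2}]\label{pallier}
Let $D,D'$ be diagonal matrices with positive eigenvalues. If $\R^n\rtimes_D\R$ and $\R^{n'}\rtimes_{D'}\R$ are SBE, then they are isomorphic. That is, the lists of eigenvalues of $D$ and $D'$ are proportional.
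\end{theorem}

The error function in \cite{Pa2} is assumed to be doubling. This is no restriction, since every $\sigma$ as in the Introduction is bounded by a concave sublinear function.

\begin{proof}[Proof of Theorem \ref{main3}]
Suppose $G$ and $G'$ are SBE. Since $E$ and $E'$ are abelian, $\fe=\bigoplus\fn_j$ and $\fe'=\bigoplus\fn'_j$. By Theorems \ref{main2} and \ref{pallier}, the eigenvalues of $D_j$ and $D'_j$ are proportional and have the same sum. So they coincide. Hence the isomorphism $Q\to Q'$ of Theorem \ref{main2} matches the weights of $\fe$ and $\fe'$ with multiplicities, and it extends to an isomorphism $G\to G'$. The converse is clear.
\end{proof}

\section{Examples}\label{examples}

We illustrate the theorems with three families of groups.

\medskip\noindent
{\bf Mapping tori.} Let $M\in GL_n(\Z)$ have eigenvalues $\lambda_1,\dots,\lambda_n$, none on the unit circle. The model of $\Z^n\rtimes_M\Z$ is $\R^n\rtimes\R$ with weights $\log|\lambda_i|$. By Theorem \ref{main3}, two such groups are SBE if and only if their multisets $\{\log|\lambda_i|\}$ agree up to a nonzero real factor.

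\medskip\noindent
{\bf A family of rank two.} For $t>0$, let $G_t=\R^4\rtimes\R^2$ have weights
\[
(1+t,0),\quad(-t,0),\quad(0,1),\quad(-1,-1).
\]
All these groups have the same four rays, and all their Heintze quotients $X_j$ are hyperbolic planes. The unordered ratio of the two collinear weights is an isomorphism invariant, and it determines $t$. So the groups $G_t$ are pairwise not SBE.

\medskip\noindent
{\bf A nonabelian radical.} Let $\alpha,\beta$ be the coordinates of $\R^2$, and consider the weights $\alpha$, $\beta$, $\alpha+\beta$, $-2\alpha-2\beta$. They define one model group with $E=\R^4$. They define another in which $E$ is the product of the Heisenberg group with $\R$, the centre of the Heisenberg factor having weight $\alpha+\beta$. The first group has four directions and the second has three. By Theorem \ref{main2} they are not SBE, although they have the same dimension and the same weights.

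\end{document}
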